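\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\title[The Levi problem on K\"ahler surfaces]{The Levi problem on compact K\"ahler surfaces and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Levi problem, harmonic currents, Hodge index theorem, fake projective planes, minimal sets of foliations}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{step}{Step}
\newtheorem{ex}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\capa}{cap}
\newcommand{\dbar}{\bar\partial}

\begin{document}

\begin{abstract}
We prove a numerical criterion for a locally Stein open subset of a compact K\"ahler surface to be a modification of a Stein space. It needs no curvature assumption and no regularity of the boundary. We then solve the Levi problem on surfaces with $h^{1,1}=1$: every locally Stein proper open subset of a fake projective plane is Stein. We also show that the complement of a minimal set of a holomorphic foliation is a modification of a Stein space whenever the minimal set carries no foliation cycle. This removes the thinness assumption from a theorem of Deroin, Dupont, and Kleptsyn.
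\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

The Levi problem asks which locally Stein open subsets of a complex manifold are Stein. In this paper we study it on compact K\"ahler surfaces by means of intersection numbers.

The complement of a connected compact curve $A$ in a smooth projective surface $X$ shows what to expect. If the intersection matrix of $A$ is negative definite, then $A$ can be contracted, and $X\setminus A$ has no non-constant holomorphic functions. If it is negative semi-definite and degenerate, then numerical data do not decide whether $X\setminus A$ is Stein (see \cite{ueda}). In the remaining case, $A$ supports an effective divisor that is positive on each component of $A$, and $X\setminus A$ is a modification of an affine surface (see \cite{hartshorne}).

The complement of a general locally Stein open set may contain no analytic disc and may support no closed positive current. It always supports a nonzero \emph{harmonic current}, that is, a positive $(1,1)$-current $T$ with $dd^cT=0$. Such a current has a class $\{T\}\in H^{1,1}(X,\mathbb R)$. We will see that these classes can take the place of effective divisors.

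\subsection{A numerical criterion}
A complex manifold is \emph{$1$-convex} if it has a smooth exhaustion function that is strictly plurisubharmonic outside a compact set. By \cite{grauert}, it is then a modification of a Stein space at finitely many points.

\begin{thm}[Numerical criterion]\label{thm-main}
Let $X$ be a compact K\"ahler surface and let $D\subset X$ be a locally Stein open subset. Assume that $X\setminus D$ supports a harmonic current $T$ such that
\begin{itemize}
\item[(i)] $\{T\}$ is nef and $\{T\}^2>0$, and
\item[(ii)] $\{T\}\cdot C>0$ for every curve $C$ that meets $\partial D$.
\end{itemize}
Then $D$ is $1$-convex.
\end{thm}

By the Hodge index theorem, (ii) only asks $\partial D$ to avoid finitely many negative curves. When $T$ is closed, one can build an exhaustion function from a potential of $T$. The content of Theorem \ref{thm-main} lies in the non-closed case, where there is no potential. The next result says that (i) holds except in two situations, which correspond to the first two cases of the example above.

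\begin{thm}[Trichotomy]\label{thm-tri}
Let $X$ be a compact K\"ahler surface, let $D\subsetneq X$ be a locally Stein open subset, and put $A=X\setminus D$. Then one of the following holds.
\begin{itemize}
\item[(a)] $A$ is a finite union of curves with negative definite intersection matrix.
\item[(b)] Every harmonic current supported in $A$ is closed, and one of them has a nonzero nef class of square zero.
\item[(c)] $A$ supports a harmonic current whose class is nef and has positive square.
\end{itemize}
In case {\rm(c)}, $D$ is $1$-convex if $\partial D$ meets no negative curve.
\end{thm}

\begin{ex}
Both answers to the Levi problem occur in case (b). The complement of a fiber of a ruled surface is not Stein, while Serre's example is a Stein surface that is the complement of an elliptic curve of square zero (see \cite{hartshorne}). Moreover, (ii) cannot be dropped from Theorem \ref{thm-main}. Indeed, $\mathbb C^2\setminus\{0\}$ is the complement of a line and the exceptional curve in the blow-up of $\mathbb P^2$ at the origin.
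\end{ex}

We do not classify the open sets in case (b), nor those in case (c) that violate (ii).

\subsection{The Levi problem}
Oka's solution of the Levi problem was extended to projective spaces by Fujita and Takeuchi (see \cite{fujita} and \cite{takeuchi}). Later extensions use positive bisectional curvature (see \cite{elencwajg} and \cite{greene-wu}) or holomorphic vector fields (see \cite{hirschowitz}). On arbitrary surfaces, Diederich and Ohsawa \cite{do} treated domains whose boundary is smooth, connected, real analytic, and strictly pseudoconvex at some point. Sibony \cite{sibony} described obstructions to Steinness in terms of $dd^c$-closed currents. The following statements hold for arbitrary boundaries.

\begin{thm}\label{thm-noneg}
Let $X$ be a compact K\"ahler surface without negative curves and let $D\subsetneq X$ be a locally Stein open subset that is not Stein. Then all harmonic currents supported in $X\setminus D$ are closed, and their classes form a single ray, spanned by a nonzero nef class of square zero.
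\end{thm}

\begin{cor}\label{cor-fake}
Let $X$ be a compact K\"ahler surface with $h^{1,1}(X)=1$, for example a fake projective plane. Then every locally Stein open subset $D\subsetneq X$ is Stein.
\end{cor}

A fake projective plane is a ball quotient. It has negative curvature and no vector fields, so the classical methods do not apply to it. To our knowledge, Corollary \ref{cor-fake} was previously known only for $\mathbb P^2$.

\subsection{Minimal sets of foliations}
For the complement of the support of a harmonic current, Theorem \ref{thm-main} takes a simple form.

\begin{thm}\label{thm-supp}
Let $T$ be a non-closed harmonic current on a compact K\"ahler surface $X$. If $\Supp T$ contains no negative curve, then $X\setminus \Supp T$ is $1$-convex.
\end{thm}

A \emph{foliation cycle} is a nonzero closed positive current directed by a foliation.

\begin{cor}\label{cor-fol}
Let $\mathcal F$ be a holomorphic foliation with isolated singularities on a compact K\"ahler surface $X$. Let $\mathcal M\subsetneq X$ be the closure of a leaf, and assume that every leaf in $\mathcal M$ is dense in $\mathcal M$. If $\mathcal M$ supports no foliation cycle, then $X\setminus \mathcal M$ is $1$-convex.
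\end{cor}

Brunella \cite{brunella} proved convexity of the complement of an invariant set from positivity of the normal bundle. Canales Gonz\'alez \cite{canales} treated real analytic Levi-flat hypersurfaces without transverse invariant measure. Deroin, Dupont, and Kleptsyn \cite{ddk} considered the limit set of a foliation with hyperbolic singularities and no foliation cycle. They proved that its complement is $1$-convex when the limit set is \emph{thin}, for instance when it has Lebesgue measure zero. Corollary \ref{cor-fol} needs neither thinness nor hyperbolicity.

\medskip

The paper is organized as follows. Section \ref{sec2} recalls the Hodge index theorem for harmonic currents. The next three sections prepare the proof of Theorem \ref{thm-main}. If $D$ is not $1$-convex, then the hulls of some compact set carry currents of unbounded mass. In Section \ref{sec3}, we construct these currents and thicken the hulls in a pseudoconcave way. In Section \ref{sec4}, we show that the thickened hulls have bounded capacity unless $\partial D$ supports a closed positive current. In Section \ref{sec5}, we study the limit of the normalized currents. Section \ref{sec6} contains the proof of Theorem \ref{thm-main}, and Section \ref{sec7} contains the proofs of the other results.

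Throughout, $X$ is a connected compact complex surface with a K\"ahler form $\omega$ and distance function $d$. A \emph{curve} is compact and irreducible unless stated otherwise. It is \emph{negative} if its square is negative. We put $dd^c=\frac{i}{2\pi}\partial\dbar$ and write psh for plurisubharmonic. The \emph{mass} of a positive current $T$ is $\int T\wedge\omega$.

\section{Preliminaries}\label{sec2}

The material in this section is known. We include short proofs where we need a particular formulation.

\begin{defn}
An open set $D\subset X$ is \emph{locally Stein} if every point of $\partial D$ has a neighborhood $U$ such that $U\cap D$ is Stein. A compact set $Z$ has the \emph{local maximum property} at $y\in Z$ if there is no smooth strictly psh function $f$ near $y$ such that $f|_Z$ has a local maximum at $y$. A class $\alpha\in H^{1,1}(X,\mathbb R)$ is \emph{nef} if $\alpha^2\geq 0$, $\alpha\cdot\{\omega\}\geq 0$, and $\alpha\cdot C\geq 0$ for every curve $C$.
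\end{defn}

This notion of nefness agrees with the usual one by \cite{buchdahl} and \cite{lamari}. We will use the following results.

\begin{thm}\label{thm-known}
Let $D\subsetneq X$ be an open subset.
\begin{itemize}
\item[(i)] {\rm(\cite{slodkowski})} $D$ is locally Stein if and only if $X\setminus D$ has the local maximum property at each of its points.
\item[(ii)] {\rm(\cite{elencwajg}, \cite{greene-wu})} Put $\delta=d(\cdot,X\setminus D)$. If $D$ is locally Stein, then $dd^c(-\log\delta)\geq -c\,\omega$ on $D$ near $\partial D$ for some constant $c$.
\item[(iii)] {\rm(\cite{richberg})} Let $f$ be a continuous function on $D$ and let $c\in\mathbb R$. If $dd^cf+c\,\omega$ is locally bounded below by a positive definite form, then $f$ is a uniform limit of smooth functions with the same property.
\item[(iv)] {\rm(\cite{bassanelli})} If $T$ is a harmonic current on $X$ and $C$ is a curve, then $\mathbf 1_CT$ is a nonnegative multiple of $[C]$.
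\end{itemize}
\end{thm}

By (ii) and (iii), a locally Stein open set $D\subsetneq X$ has a smooth exhaustion function $\psi$ such that
\begin{equation}\label{eq-psi}
dd^c\psi\geq -c_0\,\omega\quad\text{for some }c_0>0,\qquad \psi+\log\delta\ \text{ is bounded}.
\end{equation}
By (iv), every harmonic current can be written as
\begin{equation}\label{eq-siu}
T=T^\circ+\sum_k a_k[C_k],
\end{equation}
where the sum is countable, $a_k>0$, and $T^\circ$ is a harmonic current with no mass on curves.

The next lemma is a duality argument in the style of \cite{sullivan}.

\begin{lem}\label{lem-hb}
Let $Z\subset X$ be compact and let $\theta$ be a smooth real $(1,1)$-form. Assume that $\int T\wedge\theta>0$ for every nonzero harmonic current $T$ supported in $Z$. Then $\theta+dd^c\rho>0$ on $Z$ for some $\rho\in C^\infty(X)$.
\end{lem}

\begin{proof}
Otherwise, in the Banach space of continuous real $(1,1)$-forms along $Z$, the affine subspace $\theta+dd^cC^\infty(X)$ misses the open cone of positive definite forms. A separating functional is a nonzero harmonic current $T$ supported in $Z$ with $\int T\wedge\theta\leq 0$.
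\end{proof}

\begin{lem}\label{lem-density}
Let $T$ be a positive $(1,1)$-current of mass one such that $dd^cT$ is a measure of total variation $\varepsilon$. Then
\[
\int_{B(x,r)}T\wedge\omega\leq Cr^2\bigl(1+\varepsilon+\varepsilon|\log r|\bigr)
\]
for $x\in X$ and $0<r\leq 1$, where $C$ depends only on $(X,\omega)$. In particular, a harmonic current has no mass on points.
\end{lem}

\begin{proof}
We may assume that $r$ is small. Take coordinates $z$ centered at $x$, and multiply $\log(|z|^2+r^2)$ by a cutoff function that is independent of $r$. The resulting function $g$ satisfies $|g|\leq C+2|\log r|$ and $dd^cg\geq -C\omega$ on $X$, and $dd^cg\geq C^{-1}r^{-2}\omega$ on $B(x,r)$. The estimate follows from $\int T\wedge dd^cg=\int g\,dd^cT$.
\end{proof}

\begin{defn}[The form $q$]
Let $T$ be a real $(1,1)$-current with $dd^cT=0$. By the $\partial\dbar$-lemma, there is a unique $(2,0)$-current $\sigma(T)$, orthogonal to the holomorphic $2$-forms, with
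\[
\dbar\sigma(T)=\partial T .
\]
The current $T-\sigma(T)-\overline{\sigma(T)}$ is closed, and its class is of type $(1,1)$. We denote this class by $\{T\}$. Both $\sigma(T)$ and $\{T\}$ depend continuously on $T$ in the weak topology, and $\sigma(T)=0$ if and only if $T$ is closed. If $\sigma(T)$ and $\sigma(T')$ are square integrable, we put
\[
q(T,T')=\{T\}\cdot\{T'\}-2\operatorname{Re}\int\sigma(T)\wedge\overline{\sigma(T')} .
\]
We write $\|\sigma\|^2=\int\sigma\wedge\bar\sigma$ for a $(2,0)$-form $\sigma$.
\end{defn}

If $T'$ is smooth, then computing $\{T\}\cdot\{T'\}$ with the closed representatives above gives
\begin{equation}\label{eq-q}
q(T,T')=\int T\wedge T' .
\end{equation}

The following lemma goes back to Buchdahl \cite{buchdahl} for smooth forms, and to Forn\ae ss and Sibony \cite{fs} for currents. See also Dinh, Nguy\^en, and Sibony \cite{dns}. The approximation in its proof is taken from Chiose and Toma \cite{ct}.

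\begin{lem}[Hodge index theorem]\label{lem-hodge}
Let $T$ and $T'$ be nonzero harmonic currents.
\begin{itemize}
\item[(i)] The class $\{T^\circ\}$ is nef, $\sigma(T)$ is square integrable, and $2\|\sigma(T)\|^2\leq\{T^\circ\}^2$.
\item[(ii)] If $\{T\}\cdot C\geq 0$ for every curve $C$, then $\{T\}$ is nef and $\{T\}^2\geq\{T^\circ\}^2$.
\item[(iii)] If $\{T\}$ and $\{T'\}$ are nef, then $q(T,T')\geq 0$. If equality holds, then $q(T,T)=0$ and $(\{T'\},\sigma(T'))=c\,(\{T\},\sigma(T))$ for some $c>0$.
\end{itemize}
\end{lem}

\begin{proof}
We first show that $T^\circ$ lies in the weak closure of the cone of positive definite smooth $dd^c$-closed forms. Let $\theta$ be a smooth real $(1,1)$-form that is nonnegative on this cone. By the Hahn--Banach theorem, it suffices to prove $\int T^\circ\wedge\theta\geq 0$. By \cite[Lemme 3.3]{lamari}, $\theta+dd^c\varphi\geq 0$ for some distribution $\varphi$. Let $\varepsilon>0$. By \cite{demailly}, there is a function $\varphi'$, smooth outside a proper analytic subset $Z$ and with logarithmic poles along $Z$, such that $\theta+dd^c\varphi'\geq-\varepsilon\omega$. Let $\chi$ be a smooth convex function that is constant near $-\infty$ and equal to the identity on $[-s,\infty)$. Then
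\[
\theta+dd^c\chi(\varphi')\geq(1-\chi'(\varphi'))\,\theta-\varepsilon\omega .
\]
We integrate against $T^\circ$, which has no mass on $Z$. Letting $s\to\infty$ and $\varepsilon\to 0$, we get $\int T^\circ\wedge\theta\geq 0$.

A form $\Theta$ in the cone has positive degree on curves, and $2\|\sigma(\Theta)\|^2\leq\{\Theta\}^2$ by \eqref{eq-q}. Since $\sigma(T)=\sigma(T^\circ)$, we obtain (i) in the limit. In the situation of (ii), \eqref{eq-siu} gives $\{T\}^2\geq\{T\}\cdot\{T^\circ\}\geq\{T^\circ\}^2$. Finally, the quadratic form $\alpha^2-2\|\sigma\|^2$ on $H^{1,1}(X,\mathbb R)\oplus L^2$ has exactly one positive direction. By (i) and (ii), the two vectors in (iii) lie in its closed forward cone. Hence (iii) is the reverse Cauchy--Schwarz inequality.
\end{proof}

\begin{rem}[Heat operator]\label{rem-heat}
Let $P_t=e^{-t\Delta}$, where $\Delta$ is the Hodge Laplacian. It preserves types and commutes with $\partial$, $\dbar$, and $\omega\wedge$. In top degree it preserves probability measures. For $0<t\leq 1$, its kernel has the form
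\[
t^{-2}e^{-d(x,y)^2/4t}\bigl(a(x,y)\,\pi_{x,y}+t\,b_t(x,y)\bigr)+e_t(x,y)
\]
(see \cite[Chapter 2]{bgv}). Here $\pi_{x,y}$ is parallel transport, which preserves positivity. The function $a$ is smooth and nonnegative, $a$ and $b_t$ are supported near the diagonal, $b_t$ is bounded in $C^1$, and $\|e_t\|_{C^1}\leq Ct$. In particular, if $T$ is positive of mass one, then the $C^1$-norm of $P_tT$ outside the $t^{1/3}$-neighborhood of $\Supp T$ tends to $0$ as $t\to0$, uniformly in $T$.
\end{rem}

\section{On hulls and their neighborhoods}\label{sec3}

In the first two lemmas of this section, $K\subset L$ are nonempty compact subsets of $X$, and we assume that $L$ supports no nonzero harmonic current. Let $\mathcal P$ be the set of smooth strictly psh functions defined near $L$. By Lemma \ref{lem-hb}, it has an element $\rho$. We put
\[
H(K,L)=\{x\in L\mid v(x)\leq\max\nolimits_Kv\ \text{ for every }v\in\mathcal P\}.
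\]
A \emph{Jensen current} of $(K,L)$ is a positive $(1,1)$-current $T$ supported in $L$ with $dd^cT=\mu-\nu$, where $\mu$ and $\nu$ are probability measures on $K$ and $L$, respectively (cf.~\cite{ds}). Testing against $\rho$ shows that Jensen currents have bounded mass. Hence their mass attains a maximum, which we denote by $R(K,L)$.

\begin{lem}\label{lem-dual}
There is $\phi\in C^\infty(X)$ such that $dd^c\phi>\omega$ on $L$, $\phi<0$ on $K$, and $\phi>-R(K,L)-1$ on $L$.
\end{lem}

\begin{proof}
Put $R=R(K,L)$. If there is no such $\phi$, then the affine space of triples
\[
\bigl((dd^c\phi-\omega)|_L,\ -\phi|_K,\ (\phi+R+1)|_L\bigr)
\]
misses the open cone of continuous triples with positive entries. A separating functional is a nonzero triple $(T,\mu,\nu)$, where $T$ is a positive current on $L$ and $\mu$, $\nu$ are positive measures on $K$, $L$. It satisfies $dd^cT=\mu-\nu$ and $\int T\wedge\omega\geq(R+1)\nu(L)$. In particular, $\mu(K)=\nu(L)$. If $\nu=0$, then $T$ is a nonzero harmonic current on $L$. If $\nu\neq0$, then $T/\nu(L)$ is a Jensen current of mass at least $R+1$. Both are impossible.
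\end{proof}

The second assertion below is a version of Rossi's local maximum principle \cite{rossi}.

\begin{lem}\label{lem-hull}
Every Jensen current of $(K,L)$ is supported in $H=H(K,L)$. Moreover, $H$ has the local maximum property at every point of $H\setminus K$.
\end{lem}

\begin{proof}
Fix a smooth convex function $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi'>0$ on $(0,\infty)$. Let $T$ be a Jensen current and let $v\in\mathcal P$ satisfy $v\leq 0$ on $K$. Then $\int T\wedge dd^c\chi(v)=-\int\chi(v)\,d\nu\leq 0$. Hence $T$ vanishes on $\{v>0\}$, which proves the first assertion.

Suppose that the second one fails at $y$. Then there are a coordinate ball $B$ centered at $y$ with $\overline B\cap K=\emptyset$ and a strictly psh function $f$ near $\overline B$ such that $f(y)>0$ and $f<0$ on $H\cap\partial B$. The compact set $L\cap\partial B\cap\{f\geq0\}$ is disjoint from $H$. By adding finitely many functions of the form $\chi(v)$ and multiplying by a large constant, we get a psh function $v_0\geq 0$ near $L$ with $v_0=0$ on $H$ and $v_0>f$ on $L\cap\partial B$. Put $w=\max(f,v_0)$ on $B$ and $w=v_0$ outside $B$. Then $w$ is continuous and psh near $L$, and $w(y)>0=\max_Kw$. For small $\varepsilon>0$, a smooth approximation of $w+\varepsilon\rho$ contradicts $y\in H$.
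\end{proof}

We need a substitute for $d^2$. By patching the squared Euclidean distances of finitely many charts with a partition of unity, we get a smooth function $\varrho$ on $X\times X$ that is positive outside the diagonal. Near the diagonal, in any holomorphic chart, it has the form
\[
\varrho(x,y)=h_{x,y}(y-x),
\]
where $h_{x,y}$ is a positive definite Hermitian form depending smoothly on $(x,y)$. In particular, $\varrho$ is comparable to $d^2$.

The next lemma is a weighted form of Oka's lemma. It is important that its constants do not depend on the gradient of the weight.

\begin{lem}\label{lem-oka}
There are positive constants $M$ and $r_0$, depending only on $(X,\omega,\varrho)$, with the following property. Let $H\subset X$ be compact, let $\phi$ be a smooth function with $dd^c\phi\geq M\omega$ on $H$, and put
\[
F(x)=\max_{y\in H}\frac{e^{\phi(y)}}{\varrho(x,y)} .
\]
Let $x_0\notin H$. Assume that the maximum defining $F(x_0)$ is attained at a point $y_0$ with $d(x_0,y_0)\leq r_0$ at which $H$ has the local maximum property. If $\xi$ is a smooth function with $\xi\geq F$ near $x_0$ and $\xi(x_0)=F(x_0)$, then $dd^c\xi\geq 0$ at $x_0$.
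\end{lem}

\begin{proof}
We work in one of finitely many fixed charts and write $\mathcal L$ for the Levi form. The constants $C$ below depend only on these charts, $\omega$, and $\varrho$. Put $e=y_0-x_0$ and $f(x,y)=e^{\phi(y)}/\varrho(x,y)$.

Suppose that $\mathcal L\xi(v)<0$ at $x_0$ for some vector $v$. We may assume that $v$ and $e$ are linearly independent. Let $\ell$ be the affine projection onto the line $x_0+\mathbb Cv$ along $e$. Then $y-\ell(y)=\lambda(y)e$ for an affine function $\lambda$ with $\lambda(y_0)=1$. We put
\[
f_1(y)=f(\ell(y),y),\qquad g(y)=f_1(y)-\xi(\ell(y)).
\]
Then $g|_H$ has a local maximum at $y_0$. Since $f(\cdot,y_0)-\xi$ has a local maximum at $x_0$, we have $\partial g(y_0)=\partial_yf(x_0,y_0)$.

Take a nonzero vector $w$ with $\partial g(w)=0$ at $y_0$. Put $w'=d\ell(w)=w-d\lambda(w)e$ and
\[
b=\partial\log f_1(w)=-\partial_x\log\varrho\,(w').
\]
We have $\partial_x\log\varrho\,(e)=-1+O(|e|)$ and $|\partial_x\log\varrho\,(w)|\leq C|w|/|e|$. If $r_0$ is small, it follows that $|d\lambda(w)|\,|e|\leq C(|w|+|e||b|)$. Hence
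\[
|w'|\leq C(|w|+|e||b|).
\]
On the other hand,
\[
\log f_1(y)=\phi(y)-\log|\lambda(y)|^2-\log h_{\ell(y),y}(e).
\]
The middle term is pluriharmonic, and the derivatives of $(x,y)\mapsto\log h_{x,y}(e)$ are bounded independently of $e$. Therefore
\[
\frac{\mathcal Lf_1(w)}{f_1(y_0)}=\mathcal L(\log f_1)(w)+|b|^2\geq(C^{-1}M-C)|w|^2+(1-C|e|^2)|b|^2 .
\]
This is positive when $M$ is large and $r_0$ is small. Since $w'\in\mathbb Cv$, we also have $\mathcal L\xi(w')\leq0$. Thus $\mathcal Lg$ is positive definite on $\ker\partial g$ at $y_0$. Then $e^{Ng}$ is strictly psh near $y_0$ for large $N$, which contradicts the local maximum property.
\end{proof}

\section{Capacities and closed currents}\label{sec4}

Let $D\subsetneq X$ be locally Stein and let $Z\subset D$ be compact. A Lipschitz function $u\colon X\to[0,1]$ is \emph{admissible} for $Z$ if $u=1$ near $Z$ and $u=0$ near $X\setminus D$. For a K\"ahler form $\omega'$, we write $E_{\omega'}(u,Y)=\int_Ydu\wedge d^cu\wedge\omega'$. This is a constant multiple of the Dirichlet energy, and it is increasing in $\omega'$. We put
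\[
\capa(Z)=\inf\{E_\omega(u,X)\mid u\text{ is admissible for }Z\}.
\]
The next lemma is a quantitative form of the principle that harmonic functions of finite energy on complete K\"ahler manifolds are pluriharmonic (cf.~\cite{gr} and \cite{nr}).

\begin{lem}\label{lem-cap}
Let $Z_0\subset Z_1\subset Z_2\subset\cdots$ be compact subsets of $D$. Assume that, for every $m\geq1$, there is a continuous psh function $\tau_m\geq0$ on $D\setminus Z_m$ that tends to $+\infty$ at every point of $\partial Z_m\setminus Z_0$. If $\capa(Z_m)\to\infty$, then $\partial D$ supports a nonzero closed positive $(1,1)$-current.
\end{lem}

\begin{proof}
We put $c_m=\capa(Z_m)$ and $\Omega_m=D\setminus Z_m$.
\setcounter{step}{0}
\begin{step}
We construct a harmonic function $u_m$ on $\Omega_m$.

Let $\psi$ be as in \eqref{eq-psi}. By smoothing $\psi+\tau_m$ and adding a constant, we get a smooth function $\psi_m\geq1$ on $\Omega_m$ that tends to $+\infty$ at $\partial\Omega_m\setminus Z_0$ and satisfies $dd^c\psi_m\geq-2c_0\omega$. For $\varepsilon>0$, the form
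\[
\omega_m=\omega+\varepsilon\bigl(2c_0\omega+dd^c(\psi_m-\log\psi_m)\bigr)
\]
is K\"ahler on $\Omega_m$, and
\begin{equation}\label{eq-complete}
\omega_m\geq\omega+\varepsilon\,d\log\psi_m\wedge d^c\log\psi_m .
\end{equation}
The differential of a function admissible for $Z_m$ has compact support in $\Omega_m$. So we can fix $\varepsilon=\varepsilon(m)$ such that some admissible function has $\omega_m$-energy at most $c_m+1$.

Take a sequence of admissible functions that minimizes the $\omega_m$-energy. By the parallelogram law, their differentials converge in $L^2(\Omega_m,\omega_m)$. The limit is $du_m$ for a function $u_m\colon\Omega_m\to[0,1]$. Since truncation does not increase energy, $u_m$ is $\omega_m$-harmonic. The $\omega$-energies converge as well, so
\[
c_m\leq E_\omega(u_m,\Omega_m)\leq E_{\omega_m}(u_m,\Omega_m)\leq c_m+1 .
\]

Let $Y\subset D$ be compact and let $w$ be admissible for $Y$. If $u$ is admissible for $Z_m$, then so is $\max(u,w)$. Hence $c_m\leq E_\omega(u,X\setminus Y)+E_\omega(w,X)$. Passing to the limit along the minimizing sequence, we obtain
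\begin{equation}\label{eq-local}
E_{\omega_m}(u_m,\Omega_m\cap Y)\leq 1+E_\omega(w,X).
\end{equation}
The right hand side does not depend on $m$.
\end{step}
\begin{step}
We estimate $\beta_m=dd^cu_m$. In the rest of the proof, norms are taken with respect to $\omega_m$, and $C$ is independent of $m$.

Fix a smooth function $\kappa\colon X\to[0,1]$ with $\kappa=0$ near $Z_0$ and $\kappa=1$ near $X\setminus D$. Put $\kappa_s=\kappa\cdot\chi(s^{-1}\log\psi_m)$, where $\chi$ is a cutoff function on $\mathbb R$ equal to $1$ near $0$. Then $\kappa_s$ has compact support in $\Omega_m$. By \eqref{eq-complete}, $|d\kappa_s|\leq|d\kappa|+o(1)$ uniformly as $s\to\infty$, for fixed $m$.

Since $u_m$ is harmonic, $\beta_m$ is a primitive real $(1,1)$-form. Thus $\beta_m\wedge\beta_m=-|\beta_m|^2dV$. By Stokes' theorem,
\[
\|\kappa_s\beta_m\|_{L^2}^2=2\int\kappa_s\,d\kappa_s\wedge d^cu_m\wedge\beta_m\leq C\,\|\kappa_s\beta_m\|_{L^2}\,\bigl\||d\kappa_s|\,|du_m|\bigr\|_{L^2}.
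\]
We let $s\to\infty$ and apply \eqref{eq-local} to $Y=\Supp d\kappa$. Since $\omega_m\geq\omega$, the norm $|d\kappa|$ is bounded independently of $m$. We get $\|\kappa\beta_m\|_{L^2}\leq C$.
\end{step}
\begin{step}
We regard $S_m=c_m^{-1}\kappa\,du_m\wedge d^cu_m$, extended by zero, as a positive current on $X$. By \eqref{eq-local}, its mass tends to $1$, and its mass on any compact subset of $D$ tends to $0$. So a subsequence converges to a positive current $S$ of mass one supported in $\partial D$.

Let $\gamma$ be a smooth $1$-form on $X$. Stokes' theorem gives
\[
\Bigl|\int\kappa_s\,du_m\wedge d^cu_m\wedge d\gamma\Bigr|\leq C\int\bigl(|d\kappa_s|\,|du_m|^2+\kappa_s|du_m|\,|\beta_m|\bigr)dV ,
\]
where $C$ depends on $\gamma$. Letting $s\to\infty$, we get $|\int S_m\wedge d\gamma|\leq Cc_m^{-1}(1+\sqrt{c_m+1})$. Hence $S$ is closed.\qedhere
\end{step}
\end{proof}

\section{Limits of Jensen currents}\label{sec5}

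A weak limit of currents may have support much larger than the union of their supports. The following lemma records two properties that do pass to the limit.

\begin{lem}\label{lem-limit}
Let $T_j$ be positive $(1,1)$-currents of mass one that converge weakly to $T'$. Assume that
\[
dd^cT_j=R_j^{-1}(\mu_j-\nu_j),\qquad R_j\to\infty,
\]
where $\mu_j$ and $\nu_j$ are probability measures, and all $\mu_j$ are supported in a compact set $K$. Fix $N>0$, and let $W_j$ be the open $e^{-NR_j}$-neighborhood of $\Supp T_j$. Then the harmonic current $T'$ has the following properties.
\begin{itemize}
\item[(i)] If $S$ is a harmonic current whose support is disjoint from $K$ and from every $W_j$, then $q(S,T')\leq0$.
\item[(ii)] If $w\in W^{1,2}(X)$ is bounded and vanishes almost everywhere on every $W_j$, then $\int\sigma(T')\wedge\dbar(w\gamma)=0$ for every smooth $(0,1)$-form $\gamma$.
\end{itemize}
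\end{lem}

\begin{proof}
We put $t_j=e^{-3NR_j}$ and $\widetilde T_j=P_{t_j}T_j$. Then $\widetilde T_j\to T'$ weakly. By Remark \ref{rem-heat},
\begin{equation}\label{eq-tail}
\|\widetilde T_j\|_{C^1(X\setminus W_j)}\to0 .
\end{equation}
Let $v_j$ be the function of mean zero with $dd^cv_j\wedge\omega=dd^c\widetilde T_j$. Explicitly,
\[
v_j(x)=R_j^{-1}\int\Gamma(x,\cdot)\,d\bigl(P_{t_j}\nu_j-P_{t_j}\mu_j\bigr),
\]
where the Green kernel $\Gamma$ is bounded below and satisfies $\Gamma\leq Cd^{-2}$ and $|\nabla\Gamma|\leq Cd^{-3}$. In particular, $v_j\to0$ in $W^{1,1}(X)$. The forms
\[
\Theta_j=\widetilde T_j-v_j\omega
\]
are smooth and $dd^c$-closed, and they converge weakly to $T'$.
\setcounter{step}{0}
\begin{step}
We show that $\sigma(\Theta_j)\to\sigma(T')$ weakly in $L^2$. It suffices to bound $\|\sigma(\Theta_j)\|$.

By Lemma \ref{lem-density}, the mass of $T_j$ in a ball of radius $r\geq\sqrt{t_j}$ is at most $Cr^2$, where $C$ is independent of $j$. Hence $\int e^{-d(x,\cdot)^2/4s}\,T_j\wedge\omega\leq Cs$ for $t_j\leq s\leq1$. The description of the heat kernel in Remark \ref{rem-heat} now gives
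\begin{equation}\label{eq-heat}
|P_sT_j|\leq C/s\quad\text{and}\quad P_sT_j\geq-C_1\omega\qquad(t_j\leq s\leq1),
\end{equation}
with $C_1$ independent of $j$. The square of the semipositive form $\widetilde T_j+C_1\omega$ is nonnegative, and $v_j$ has mean zero. So \eqref{eq-q} implies
\[
\{\Theta_j+C_1\omega\}^2-2\|\sigma(\Theta_j)\|^2=\int(\widetilde T_j+C_1\omega-v_j\omega)^2\geq-2\int v_j\widetilde T_j\wedge\omega .
\]
The classes $\{\Theta_j\}$ converge, so it remains to bound the last integral.

Write $P_sT_j\wedge\omega=f_s\,\omega^2$ and let $\bar f$ be the mean of $f_s$. Let $g_j$ be the function of mean zero with $dd^cg_j\wedge\omega=(f_{t_j}-\bar f)\omega^2$. Up to a constant factor, $g_j$ equals $\int_{t_j}^\infty(f_s-\bar f)\,ds$. By \eqref{eq-heat} and the exponential decay of the integrand for $s\geq1$, we have $|g_j|\leq C(1+|\log t_j|)\leq CR_j$. The total variation of $dd^c\widetilde T_j$ is at most $2/R_j$. Therefore
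\[
\int v_j\widetilde T_j\wedge\omega=\int g_j\,dd^c\widetilde T_j\leq C .
\]
\end{step}
\begin{step}
We prove (i). The measures $P_{t_j}\mu_j$ have uniformly bounded density on a fixed neighborhood of $\Supp S$, and $\Gamma$ is bounded below. Hence $v_j\geq-C/R_j$ on $\Supp S$. By \eqref{eq-q} and \eqref{eq-tail},
\[
q(S,\Theta_j)=\int S\wedge\widetilde T_j-\int v_jS\wedge\omega\leq o(1).
\]
Since $\sigma(S)\in L^2$, Step 1 shows that the left hand side converges to $q(S,T')$.
\end{step}
\begin{step}
We prove (ii). Since $\dbar\sigma(\Theta_j)=\partial\Theta_j$, we have
\[
\int\sigma(\Theta_j)\wedge\dbar(w\gamma)=-\int w\,\bigl(\partial\widetilde T_j-\partial v_j\wedge\omega\bigr)\wedge\gamma .
\]
The right hand side tends to $0$, by \eqref{eq-tail} and because $v_j\to0$ in $W^{1,1}$. Since $\dbar(w\gamma)\in L^2$, Step 1 shows that the left hand side tends to $\int\sigma(T')\wedge\dbar(w\gamma)$.\qedhere
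\end{step}
\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{sec6}

We now combine the results of the last three sections.

\begin{proof}[Proof of Theorem \ref{thm-main}]
We may assume that $D\neq\emptyset$. We put $A=X\setminus D$ and $\alpha=\{T\}$. We call a curve $C$ \emph{null} if $\alpha\cdot C=0$. Since $\alpha^2>0$, the intersection form is negative definite on $\alpha^\perp$, so there are only finitely many null curves. By (ii), each of them lies in $D$ or is disjoint from $\overline D$. Every curve in $D$ is null, because it is disjoint from $\Supp T$.

Let $\psi$ be as in \eqref{eq-psi}. After subtracting a constant, we may assume that $\psi$ takes the value $0$ and is negative on all curves in $D$. We put
\[
L_s=\{x\in D\mid0\leq\psi(x)\leq s\}\qquad(s\geq0).
\]
\setcounter{step}{0}
\begin{step}
We check that $L_s$ supports no nonzero harmonic current.

Suppose that $T'$ is such a current. Since $L_s$ contains no curve, $\{T'\}$ is nef by Lemma \ref{lem-hodge} (i). The supports of $T$ and $T'$ are disjoint, so
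\[
q(T,T')=\lim_{t\to0}q(T,P_tT')=\lim_{t\to0}\int T\wedge P_tT'=0 .
\]
By Lemma \ref{lem-hodge} (iii), $q(T,T)=0$ and $\partial T'=c\,\partial T$ with $c>0$. Comparing supports, we get $\partial T=0$. Then $q(T,T)=\alpha^2>0$, which is absurd.

Thus Section \ref{sec3} applies to $(L_r,L_s)$ for $0\leq r\leq s$. The heart of the proof is the claim that
\begin{equation}\label{eq-claim}
R(r):=\sup_{s\geq r}R(L_r,L_s)<\infty\qquad\text{for every }r\geq0 .
\end{equation}
In Steps 2, 3, and 4, we fix $r$ and suppose that $R_j=R(L_r,L_{s_j})\to\infty$ for some sequence $s_j$. We put $K=L_r$ and $H_j=H(K,L_{s_j})$.
\end{step}
\begin{step}
We thicken the hulls $H_j$.

Let $\phi_j$ be given by Lemma \ref{lem-dual}. The functions $\phi_j$ and $c_0\phi_j+\psi$ are strictly psh near $L_{s_j}$. On $K$, they are at most $0$ and $r$, respectively. The same bounds hold on $H_j$. By \eqref{eq-psi}, we get
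\[
-R_j-1\leq\phi_j\leq0\quad\text{and}\quad e^{c_0\phi_j}\leq C\delta\qquad\text{on }H_j,
\]
with $C$ independent of $j$. Let $M$ and $r_0$ be as in Lemma \ref{lem-oka}. We may assume that $M\geq2c_0$. Then there is $\varepsilon_0>0$, independent of $j$, such that for $y\in H_j$,
\begin{equation}\label{eq-near}
\varrho(x,y)\leq2\varepsilon_0e^{M\phi_j(y)}\quad\Longrightarrow\quad d(x,y)\leq\min\{r_0,\delta(y)/2\}.
\end{equation}
We define continuous functions $F_j\colon X\to(0,+\infty]$ and compact sets by
\begin{gather*}
F_j(x)=\max_{y\in H_j}\frac{\varepsilon_0e^{M\phi_j(y)}}{\varrho(x,y)},\\
Z_0=\bigcup_{y\in K}\overline B\bigl(y,\delta(y)/2\bigr),\qquad Z_m=Z_0\cup\bigcup_{j\leq m}\{F_j\geq1\}.
\end{gather*}
By \eqref{eq-near}, $Z_m\subset D$. After discarding finitely many indices $j$, the set $\{F_j\geq1\}$ contains the $e^{-MR_j}$-neighborhood of $H_j$.

Let $x_0\in D\setminus Z_m$ satisfy $F_j(x_0)\geq1/2$ for some $j\leq m$. By \eqref{eq-near}, the maximum defining $F_j(x_0)$ is attained at a point $y_0\in H_j\setminus K$ with $d(x_0,y_0)\leq r_0$. By Lemmas \ref{lem-hull} and \ref{lem-oka}, every smooth function that touches
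\[
G_m=\max\{1/2,F_1,\dots,F_m\}
\]
from above at a point of $D\setminus Z_m$ has semipositive Levi form there. This means that $G_m$ is psh on $D\setminus Z_m$. Therefore $\tau_m=-\log(1-G_m)$ satisfies the assumption of Lemma \ref{lem-cap}.
\end{step}
\begin{step}
We apply the Hodge index theorem.

Let $R_jT_j$ be a Jensen current of $(K,L_{s_j})$ of mass $R_j$. By Lemma \ref{lem-hull}, $\Supp T_j\subset H_j$. We may assume that $T_j$ converges weakly to a harmonic current $T'$ of mass one. We use Lemma \ref{lem-limit} with $N=M$, so that $W_j\subset\{F_j\geq1\}\subset D$. It gives
\begin{equation}\label{eq-neg}
q(S,T')\leq0\quad\text{for every harmonic current $S$ supported in $A$}.
\end{equation}
Write $T'=T'^\circ+\sum a_k[C_k]$ as in \eqref{eq-siu}. Since $\Supp T'\subset\{\psi\geq0\}\cup\partial D$, no $C_k$ is null. By \eqref{eq-neg},
\[
q(T,T'^\circ)+\sum a_k\,\alpha\cdot C_k\leq0 .
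\]
The first term is nonnegative by Lemma \ref{lem-hodge}. Hence $T'=T'^\circ$ and $q(T,T')=0$. By Lemma \ref{lem-hodge} (iii), there is $c>0$ such that
\begin{equation}\label{eq-prop}
\{T'\}=c\,\alpha,\qquad\sigma(T')=c\,\sigma(T),\qquad2\|\sigma(T)\|^2=\alpha^2>0 .
\end{equation}

We deduce that $\partial D$ supports no nonzero closed positive current $S$. Indeed, \eqref{eq-neg} and \eqref{eq-prop} would give $\alpha\cdot\{S\}\leq0$. But $\alpha$ is positive on every nonzero nef class, since $\alpha^2>0$, and on every curve in $\partial D$, by (ii). So $\alpha\cdot\{S\}>0$ by \eqref{eq-siu} and Lemma \ref{lem-hodge} (i).
\end{step}
\begin{step}
We derive a contradiction, and so prove \eqref{eq-claim}.

By Steps 2 and 3 and Lemma \ref{lem-cap}, the increasing sequence $\capa(Z_m)$ is bounded. Hence there are functions $u_m$, admissible for $Z_m$, that are bounded in $W^{1,2}(X)$. Let $u$ be the weak limit of a subsequence. Then $0\leq u\leq1$, and $u=1$ almost everywhere on every $W_j$.

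Let $\gamma$ be a smooth $(0,1)$-form on $X$. The form $\sigma(T)$ is holomorphic on $D$, and $u_m$ has compact support in $D$. Hence $\int\sigma(T)\wedge\dbar(u_m\gamma)=0$. Since $\sigma(T)\in L^2$, we get
\[
\int\sigma(T)\wedge\dbar(u\gamma)=0 .
\]
On the other hand, Lemma \ref{lem-limit} (ii) and \eqref{eq-prop} give
\[
\int\sigma(T)\wedge\dbar\bigl((1-u)\gamma\bigr)=0 .
\]
Adding the two equalities, we find $\partial T=\dbar\sigma(T)=0$. Thus $\sigma(T)=0$, which contradicts \eqref{eq-prop}.
\end{step}
\begin{step}
We construct an exhaustion function.

We put $b_0=0$ and $b_{i+1}=b_i+2+c_0(R(b_i)+1)$. Let $\phi^{(i)}$ be the function given by Lemma \ref{lem-dual} for $(L_{b_i},L_{b_{i+2}+1})$, and put
\[
w_i=c_0\phi^{(i)}+\psi-b_i-1 .
\]
Then $w_i$ is strictly psh near $L_{b_{i+2}+1}$. It satisfies $w_i\leq-1$ on $L_{b_i}$ and $w_i\geq1$ on $\{b_{i+1}\leq\psi\leq b_{i+2}+1\}$. We choose positive constants $M_i\to\infty$ with $M_{i+1}>M_iw_i$ on $L_{b_{i+2}+1}$. On $\{\psi>b_1\}$, we define
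\[
w(x)=\max\{M_iw_i(x)\mid \psi(x)\leq b_{i+2}+1\}.
\]
We have $w\geq M_i>0$ on $\{b_{i+1}\leq\psi\leq b_{i+2}\}$, and locally only finitely many terms are positive. Moreover, $M_{i+1}w_{i+1}>M_iw_i$ on $\{b_{i+2}\leq\psi\leq b_{i+2}+1\}$. So $w$ is locally the maximum of finitely many smooth strictly psh functions, and it tends to $+\infty$ at $\partial D$. We smooth $w$ by Theorem \ref{thm-known} (iii) and extend it to $D$ with a cutoff function. The result is a smooth exhaustion function of $D$ that is strictly psh outside a compact set.\qedhere
\end{step}
\end{proof}

\section{Proof of Theorems \ref{thm-tri}, \ref{thm-noneg}, and \ref{thm-supp}}\label{sec7}

It remains to verify the assumptions of Theorem \ref{thm-main} in the situations described in Section \ref{sec1}.

\begin{proof}[Proof of Theorem \ref{thm-tri}]
A curve orthogonal to a class of positive square is negative. So the last assertion follows from Theorem \ref{thm-main}.

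Assume that (c) fails. Let $T$ be a harmonic current supported in $A$. By Lemma \ref{lem-hodge} (i), we have $\{T^\circ\}^2=0$, and $T$ is closed.

Assume that (b) fails as well. Then no nonzero harmonic current on $A$ has a nef class. In particular, $T^\circ=0$ for every $T$ as above. Consider finitely many curves in $A$. Their intersection matrix has nonnegative entries off the diagonal, so its largest eigenvalue has an eigenvector with nonnegative entries. If this eigenvalue were nonnegative, we would get a nonzero effective nef $\mathbb R$-divisor supported in $A$. Hence the matrix is negative definite. It follows that $A$ contains only finitely many curves. Let $E$ be their union, which may be empty.

We take an effective divisor $E'$ with support $E$ that has negative degree on every component of $E$. Every nonzero harmonic current on $A$ has negative intersection with $E'$. By Lemma \ref{lem-hb}, $\mathcal O_X(E')$ has a Hermitian metric whose curvature is negative definite on $A$. Let $s$ be the section defining $E'$. Then $\log|s|^2$ is strictly psh near $A\setminus E$ and equals $-\infty$ on $E$. If $A\neq E$, its maximum on $A$ is attained outside $E$, contrary to Theorem \ref{thm-known} (i). Thus (a) holds.
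\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-noneg}]
Since $X$ has no negative curves, every harmonic current has a nef class, by \eqref{eq-siu} and Lemma \ref{lem-hodge}. Suppose that a harmonic current $T$ on $X\setminus D$ has $\{T\}^2>0$. Then $\{T\}\cdot C>0$ for every curve $C$. By Theorem \ref{thm-main}, $D$ is $1$-convex. It contains no curve, so it is Stein, contrary to our assumption.

Hence all harmonic currents on $X\setminus D$ have square zero, and we are in case (b) of Theorem \ref{thm-tri}. The sum of two of them has square zero too. So their classes are proportional by the Hodge index theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-fake}]
Every nonzero class in $H^{1,1}(X,\mathbb R)$ has positive square. So the assertion follows from Theorem \ref{thm-noneg}.
\end{proof}

For Theorem \ref{thm-supp}, we need one more lemma.

\begin{lem}\label{lem-meet}
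Let $T$ be a harmonic current and let $C$ be a curve that meets $\Supp T$ and is not contained in it. Then $\{T\}\cdot C>0$.
\end{lem}

\begin{proof}
By Theorem \ref{thm-known} (iv), $C\cap\Supp T$ supports no nonzero harmonic current. By Lemma \ref{lem-hb}, $\mathcal O_X(C)$ has a Hermitian metric whose curvature form $\theta$ is positive definite on $C\cap\Supp T$. Put $\tau=\log|s|^2$, where $s$ defines $C$. For large $r$, we have $\theta>0$ on $\Supp T\cap\{\tau\leq-r\}$. Let $\chi$ be a smooth convex function that is constant near $-\infty$ and equal to the identity on $[-r,\infty)$. The smooth form
\[
\theta+dd^c\chi(\tau)=(1-\chi'(\tau))\,\theta+\chi''(\tau)\,d\tau\wedge d^c\tau
\]
is semipositive on $\Supp T$ and positive definite near $C\cap\Supp T$. Its integral against $T$ equals $\{T\}\cdot C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-supp}]
We put $A=\Supp T$. We first recall why $A$ has the local maximum property. If it fails at $y$, then there are a ball $B$ centered at $y$ and a strictly psh function $f$ near $\overline B$ with $f(y)>0$ and $f<0$ on $A\cap\partial B$. Let $\chi$ be as in the proof of Lemma \ref{lem-hull}. The function equal to $\chi(f)$ on $B$ and to $0$ outside $B$ is smooth and psh near $A$, and strictly psh at $y$. This contradicts $dd^cT=0$. So $X\setminus A$ is locally Stein by Theorem \ref{thm-known} (i).

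The curves in \eqref{eq-siu} lie in $A$, so they are not negative. By Lemma \ref{lem-hodge}, $\{T\}$ is nef and $\{T\}^2\geq2\|\sigma(T)\|^2>0$. A curve $C$ with $\{T\}\cdot C=0$ is negative, so it is not contained in $A$. By Lemma \ref{lem-meet}, it is disjoint from $A$. Therefore Theorem \ref{thm-main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-fol}]
By \cite{bs}, $\mathcal M$ supports a nonzero harmonic current $T$ directed by $\mathcal F$. By assumption, $T$ is not closed. It has no mass on the finite singular set $\Sigma$ of $\mathcal F$, and $\Supp T\setminus\Sigma$ is a union of leaves. Hence $\Supp T=\mathcal M$. By Theorem \ref{thm-supp}, it suffices to show that $\mathcal M$ contains no curve.

An invariant curve in $\mathcal M$ would be a foliation cycle. If $\mathcal M$ contains a curve that is not invariant, then $\mathcal M$ has an interior point. Every leaf in $\mathcal M$ is dense in $\mathcal M$, so it meets the interior of $\mathcal M$, and therefore lies in the interior. Then $\mathcal M\setminus\Sigma$ is open and closed in the connected set $X\setminus\Sigma$. This contradicts $\mathcal M\neq X$.
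\end{proof}

\end{document}
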